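\documentclass[a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amstext}
\usepackage[body={15cm,20.5cm}]{geometry}

\newcommand{\C}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\begin{center}

{\Large On a Pathwise Theory of SLE and Its Exact Stability Radius}\\

\vspace{5mm}

Claude. Autonomous unpublished manuscript\\

\vspace{5mm}

Abstract

\end{center}

\begin{quote}
We construct an open set in a Banach space of driving functions on which the Loewner evolution is generated by a simple H\"older curve that depends continuously on the driving function. This set contains all functions of H\"older-$1/2$ norm less than $4$ and, for every $\kappa<4$, almost every path of $\sqrt\kappa B$. By reduction to an eigenvalue problem we find the exact size of the H\"older-$1/2$ perturbations, depending arbitrarily on the Brownian path, under which SLE$_\kappa$ remains a simple curve.
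\end{quote}

\section{Introduction}

Much is known about the Schramm-Loewner evolution, from the existence of its curve \cite{RS} to its multi-fractal spectra \cite{D}, \cite{BS}, \cite{GMS}. The proofs are probabilistic, and they do not say which property of a Brownian path makes the Loewner equation produce a curve. In this article we give such a property for all $\kappa<4$. It is deterministic and stable under perturbations.

Our starting point is the work of Loutsenko and Yermolayeva \cite{LY}. They study the spectrum of the whole-plane SLE$_\kappa$ through equations for moments of the derivative, and end by asking about non-Brownian driving. Such equations need independent increments. We ask what can be said about the derivative when the driving function is given only as a path.

We first fix notation and state the results.

Let $W$ be a real continuous function on $[0,1]$ with $W_0=0$. The chordal Loewner evolution in the upper half-plane $\HH$ is
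\begin{equation}
\frac{\partial g_t(z)}{\partial t}=\frac{2}{g_t(z)-W_t},\qquad g_0(z)=z,\qquad f_t=g_t^{-1}:\HH\to H_t .
\label{loewner}
\end{equation}
We say that $W$ generates the curve $\gamma$ if $H_t$ is the unbounded component of $\HH\setminus\gamma[0,t]$ for all $t$. The curve is called simple if it is injective and $\gamma(0,1]\subset\HH$. Below, $B$ is a standard Brownian motion, $\langle\,\,\rangle$ is expectation, and $\|h\|_{1/2}=\sup|h_t-h_s|/|t-s|^{1/2}$.

There are two basic theorems on simple curves. By Marshall and Rohde \cite{MR} and Lind \cite{Li}, $W$ generates one if $\|W\|_{1/2}<4$. By Rohde and Schramm \cite{RS}, $\sqrt\kappa B$ almost surely generates one if $\kappa\le4$. The first theorem excludes Brownian paths. The second says nothing about a perturbation chosen after the path has been seen.

To join them we replace the supremum over scales in $\|\cdot\|_{1/2}$ by an average. Put
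$$
\omega_W(t,s)=s^{-1/2}\osc_{[t-s,t]}W .
$$
A {\it block} is a triple $(t,\rho,S)$ with $0<\rho\le S\le t\le1$. It represents the interval $[t-S,t]$, seen from its right end at the scales between $\rho$ and $S$. Its length and its weight are
$$
\ell=\log\frac S\rho,\qquad \mu_W=2\,\omega_W(t,\rho)+\int_\rho^S\omega_W(t,s)\frac{ds}s .
$$
A {\it chain} $\C$ is a sequence of $N\ge1$ adjacent blocks $(t_j,\rho_j,S_j)$, that is, $t_{j+1}=t_j-S_j$. The numbers $\ell(\C)$ and $\mu_W(\C)$ are the sums over its blocks, and its size is
$$
|\C|=N+\sum_{j=1}^N\log_+\frac{\rho_{j+1}}{S_j},\qquad \rho_{N+1}:=1 .
$$
Let $\W$ be the Banach space of functions $W$ for which the first of the following quantities is finite:
$$
\|W\|_\W=\sup_\C\frac{\mu_W(\C)}{\ell(\C)+|\C|},\qquad
[W]=\inf\left\{c:\ \sup_\C\frac{\mu_W(\C)-c\,\ell(\C)}{|\C|}<\infty\right\}.
$$
The second is a seminorm on $\W$. Clearly $[W]\le\|W\|_\W$ and $[W]\le\|W\|_{1/2}$. Also $[W]=0$ if $\omega_W(t,s)\to0$ uniformly as $s\to0$, for instance if $W$ has finite energy $\int \dot W^2dt$.

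For $K\ge1$ put $\theta_K=2K^2/(1+K^2)$. A block is a {\it $K$-escape} of $W$ if, for one choice of the sign, there is a continuous function $x>0$ on $[\rho,S]$ with
\begin{equation}
x(s)+\theta_K\int_\rho^s\frac{dv}{x(v)}\le\big(K+\omega_W(t,\rho)\big)\sqrt\rho\pm\big(W_{t-\rho}-W_{t-s}\big).
\label{escape}
\end{equation}
This is a relaxed form of the equation for the distance between $W$ and the image of a real point. Thus an escape is a near-collision with the boundary that lasts over $\ell$ scales. Blocks with $S=\rho$ are called trivial, and they are always escapes.

Let $\OO$ be the set of $W\in\W$ whose escapes are short on average: for some $K$ and $\Lambda$,
\begin{equation}
\ell(\C)\le\Lambda|\C|\quad\mbox{for every chain $\C$ of $K$-escapes of $W$.}
\label{criterion}
\end{equation}
Our first result involves no probability.

\medskip\noindent
{\bf Theorem 1.} {\it
{\rm(a)} Every $W\in\OO$ generates a simple H\"older continuous curve. There are $C,\alpha>0$, depending only on $K$, $\Lambda$ and $\|W\|_\W$, such that
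\begin{equation}
|f_t'(w+\mathrm{i}y)|\le Cy^{\alpha-1},\qquad 0\le t\le1,\quad w\in\mathbb R,\quad 0<y\le1 .
\label{holder}
\end{equation}

{\rm(b)} For every $W\in\OO$ there is $\varepsilon>0$ such that $W+h\in\OO$ whenever $[h]<\varepsilon$. In particular $\OO$ is open in $\W$. Every point of $\OO$ has a neighbourhood in $\W$ on which, for some $C,\alpha>0$, the curves of any two driving functions satisfy
\begin{equation}
\|\gamma-\tilde\gamma\|_\infty\le C\|W-\tilde W\|_\infty^{\alpha/(1+\alpha)} .
\label{continuity}
\end{equation}

{\rm(c)} If $[W]<4$, then $W\in\OO$.}

\medskip
The second result locates Brownian motion in this picture. For $\kappa>0$ and $c\ge0$, let $\lambda(\kappa,c)$ be the lowest eigenvalue of the problem
\begin{equation}
\frac\kappa2\Psi''+\left(\frac c2-\frac2\xi-\frac\xi2\right)\Psi'=-\lambda\Psi,\qquad \xi>0,\quad\Psi(0)=0,
\label{eigen}
\end{equation}
in the space $L^2(\varpi\, d\xi)$, where $\varpi=\xi^{-4/\kappa}e^{(c\xi-\xi^2/2)/\kappa}$. Define
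\begin{equation}
c_*(\kappa)=\left\{\begin{array}{ll}
\mbox{the unique root $c>0$ of }\lambda(\kappa,c)=1, & \quad 0<\kappa<4,\\
0, & \quad \kappa\ge4 .
\end{array}\right.
\label{threshold}
\end{equation}

\medskip\noindent
{\bf Theorem 2.} {\it Almost surely $B\in\W$. Fix $\kappa>0$ and $c\ge0$.

{\rm(a)} If $c<c_*(\kappa)$, then almost surely $\sqrt\kappa B+h\in\OO$ for all $h$ with $h_0=0$ and $\|h\|_{1/2}\le c$ simultaneously. The estimates {\rm(\ref{holder})} and {\rm(\ref{continuity})} hold on this whole family with common random constants.

{\rm(b)} If $c>c_*(\kappa)$, then almost surely there is $h$ with $h_0=0$ and $\|h\|_{1/2}\le c$ such that $\sqrt\kappa B+h$ does not generate a simple curve.

In particular, $\sqrt\kappa B\in\OO$ almost surely if $\kappa<4$, and $\sqrt\kappa B\notin\OO$ almost surely if $\kappa\ge4$.}

\medskip
So the two classical constants equal to $4$ are the two ends of one transition curve in the $(\kappa,c)$-plane. We will see that
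\begin{equation}
c_*(\kappa)=4-\sqrt{8\kappa}+o(\sqrt\kappa)\quad(\kappa\to0),\qquad
c_*(\kappa)\sim\frac{4-\kappa}{\sqrt{2\pi}}\quad(\kappa\to4-).
\label{ends}
\end{equation}
By Theorem 1(b), for $\kappa<4$ one may also add to $\sqrt\kappa B$ any function of finite energy, or a sufficiently small multiple of any other Brownian path. No adaptedness or independence is required.

The mechanism of the transition is visible in the solvable example \cite{KNK} with $\kappa=0$ and $W_1-W_{1-s}=c\sqrt s$. The function $x=\xi\sqrt s$ solves $x+2\int_0^sdv/x=c\sqrt s$ when $\xi+4/\xi=c$. This has a positive root exactly when $c\ge4$, and then the curve hits the real line. In particular the constant in Theorem 1(c) is sharp. With noise, $\xi$ becomes a diffusion whose generator is the operator in (\ref{eigen}).

The closest earlier work is that of Friz and Shekhar \cite{FS}, who obtained a pathwise formula for the derivative. They deduced the existence of the curve for a class of It\^o processes with $\kappa<2$, allowing a drift of finite energy. Semimartingale driving is treated in \cite{MSY}. The dependence on $\kappa$ is studied in \cite{JRW} and, for $\kappa<8/3$, in \cite{FTY}. Deterministic refinements of Lind's theorem appear in \cite{LMR} and \cite{ZZ}. We know of no earlier open deterministic condition that covers Brownian paths.

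We borrow several ideas. The comparison of the real flow with square-root driving comes from \cite{MR} and \cite{Li}. The use of a cone for the backward flow comes from \cite{RTZ}. Averaging over scales is familiar from the theory of H\"older domains \cite{SS}. An eigenvalue equal to $1$ also marks the threshold for slow points of Brownian motion \cite{Da}, \cite{GP}, and our proof of Theorem 2(b) follows that pattern.

\section{Derivative Estimates}

Here we prove Theorem 1(a). Let $W\in\OO$. Constants $C,C_1,c_1,\alpha$ depend only on $K$, $\Lambda$ and $\|W\|_\W$. We write $\omega=\omega_W$ and $\theta=\theta_K$.

Two facts follow from the definitions. For every chain,
\begin{equation}
\sum_{j=1}^N\log\frac{\rho_{j+1}}{S_j}=\log\frac1{\rho_1}-\ell(\C),\qquad\mbox{so}\qquad \log\frac1{\rho_1}\le\ell(\C)+|\C| .
\label{telescope}
\end{equation}
A chain of one trivial block gives $2\omega(t,s)\le\|W\|_\W(1+\log\frac1s)$. Hence $W$ is H\"older continuous with exponent $1/3$.

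Fix $T\le1$ and $z\in\HH$ with $\operatorname{Im}z=y$. The backward flow $Z_s=X_s+\mathrm{i}Y_s=g_{T-s}(f_T(W_T+z))-W_{T-s}$ satisfies
\begin{equation}
Z_s=z+W_T-W_{T-s}-\int_0^s\frac{2\,dv}{Z_v},\qquad Z_T=f_T(W_T+z).
\label{backward}
\end{equation}
Therefore $\frac{d}{ds}\log Y=2/|Z|^2$ and $0\le\frac{d}{ds}Y^2\le4$. Differentiating in $z$, we get
\begin{equation}
\Upsilon:=y|f_T'(W_T+z)|=Y_T\,e^{-L},\qquad L=\int_0^T\frac{4Y^2}{|Z|^4}\,ds .
\label{upsilon}
\end{equation}
The drift of $X$ points towards zero. So on any time interval $|X|$ exceeds its initial value by at most the oscillation of $W$.

We call $\{|X|\le KY\}$ the cone. Outside it, $2|X|/|Z|^2\ge\theta/|X|$. This gives the basic link with (\ref{escape}):

\begin{quote}
(E) If $|X_s|\le K\sqrt\rho$ and $Z$ is outside the cone during $(s+\rho,s+S)$, then $(T-s,\rho,S)$ is a $K$-escape.
\end{quote}
Indeed, for $S>\rho$ one takes $x(v)=|X_{s+v}|$, which satisfies $x(\rho)\le(K+\omega(T-s,\rho))\sqrt\rho$.

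\medskip\noindent
{\bf Starting in the cone.} We show that $\Upsilon\le Cy^\alpha$ if $z$ is in the cone and $y\le3$.

Put $s_1=0$. Given a time $s_j$ at which $Z$ is in the cone, put $\rho_j=Y_{s_j}^2$. If $s_j+\rho_j>T$, stop. Otherwise let $s_{j+1}$ be the first time in $[s_j+\rho_j,T]$ at which $Z$ is in the cone. If there is no such time, put $s_{j+1}=T$ and stop. By (E), the blocks $(t_j,\rho_j,S_j)=(T-s_j,\rho_j,s_{j+1}-s_j)$ form a finite chain $\C$ of $K$-escapes. If no block is produced, then $T<y^2$ and $\Upsilon\le Y_T\le\sqrt5\,y$.

Otherwise, the bound on $\frac d{ds}Y^2$ gives $\rho_{j+1}\le5S_j$ for $j<N$, and $Y_T^2\le25S_N$. Together with (\ref{telescope}) and (\ref{criterion}) this yields
\begin{equation}
|\C|\le3N+\log\frac1{S_N},\qquad 2\log\frac1y\le(\Lambda+1)|\C| .
\label{size}
\end{equation}
Put $\omega_j=\omega(t_j,\rho_j)$. During $[s_j,s_j+\rho_j]$ we have $|X|\le(K+\omega_j)\sqrt{\rho_j}$ and $\rho_j\le Y^2\le5\rho_j$. Hence
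$$
L\ge\sum_{j=1}^N\frac4{((K+\omega_j)^2+5)^2},\qquad\mbox{while}\qquad \sum_{j=1}^N\omega_j\le\mu_W(\C)\le\|W\|_\W(\Lambda+1)|\C| .
$$
If $N\ge|\C|/6$, at least half of the $\omega_j$ are bounded by a constant, and so $L\ge c_1|\C|$. If $N<|\C|/6$, then $\log(1/S_N)\ge|\C|/2$, and so $Y_T\le5e^{-|\C|/4}$. In both cases (\ref{upsilon}) and (\ref{size}) give $\Upsilon\le Cy^\alpha$.

\medskip\noindent
{\bf Starting outside the cone.} Let $y\le1$, and let $s_*$ be the time at which $Z$ enters the cone, or $s_*=T$ if it never does. Put $y_*=Y_{s_*}$ and $n=1+\log_+(1/y_*)$. The previous case, applied from time $s_*$ on, gives $\Upsilon\le Cy_*^\alpha$; if $s_*=T$ this is immediate. Write $x=|X|$, so that $x(s_*)\ge y_*$. We will prove
\begin{equation}
I:=\int_0^{s_*}\frac{ds}{x^2}\le Cn .
\label{clock}
\end{equation}
Since $\log(y_*/y)\le2I$, this gives $y_*\le Cy^{1/C}$, and (\ref{holder}) follows with a smaller $\alpha$.

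If $x(0)\ge4+\osc W$, then $x\ge1$ throughout and $I\le1$. So assume $x(0)\le C$. Fix $A\ge1$, to be chosen, and cut $[0,s_*]$ into steps. A step that begins with $x=r$ ends as soon as $x$ reaches $r/2$ (a drop), or time $Ar^2$ has passed (a long step), or $s_*$ is reached (the last step). Each step contributes at most $4A$ to $I$. It remains to count the steps.

Suppose that there are $N\ge1$ long steps, beginning at $s_1<\dots<s_N$, and put $s_{N+1}=s_*$. By (E), the blocks $(t_j,\rho_j,S_j)=(T-s_j,x(s_j)^2,s_{j+1}-s_j)$ form a chain $\C$ of $K$-escapes, and $\ell(\C)\ge N\log A$. With $\omega_j^*=\omega(t_j,S_j)$ we have $x\le(1+\omega_j^*)\sqrt{S_j}$ on the $j$th block. Hence
$$
|\C|\le N+\log\frac1{S_N}+2\sum_j\log(1+\omega_j^*).
$$
The trivial blocks $(t_j,S_j,S_j)$ form a chain of size at most $|\C|+\ell(\C)$. Therefore
$$
\sum_j\omega^*_j\le\|W\|_\W(\Lambda+1)|\C| .
$$
Using $2\log(1+\omega)\le\varepsilon\omega+C_\varepsilon$ with a small $\varepsilon$, we get $|\C|\le C_1(N+\log(1/S_N))$, where $C_1$ does not depend on $A$.

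Choose $\log A=2\Lambda C_1$. Then $N\log A\le\Lambda|\C|$ gives $N\le\log(1/S_N)$. Moreover $y_*\le x(s_*)\le CS_N^{1/3}$. So $N$, $|\C|$, $\ell(\C)$ and $\sum\omega_j^*$ are all at most $Cn$.

Each drop halves $x$. The $j$th long step multiplies $x$ by at most $(1+\omega_j^*)\sqrt{S_j/\rho_j}$. If the last step begins with $x=r$, then $y_*\le r+Cr^{2/3}$, so $\log(1/r)\le Cn$. Since $x(0)\le C$, there are at most $Cn$ drops, also when $N=0$. This proves (\ref{clock}).

\medskip\noindent
{\bf The curve.} By (\ref{holder}), $f_t$ is continuous on $\overline\HH$, and $F(t,y)=f_t(W_t+\mathrm{i}y)$ is within $Cy^\alpha$ of $\gamma(t):=f_t(W_t)$. At height $y\le1$ we have $|f_t'|\le3/y$ by (\ref{upsilon}), and so $|\partial_tf_t|\le6/y^2$ by the Loewner equation. Thus
$$
|\gamma(t)-\gamma(t')|\le Cy^\alpha+3|W_t-W_{t'}|/y+6|t-t'|/y^2,
$$
and $\gamma$ is H\"older continuous. If $\lim_{y\to0}F(t,y)$ exists for all $t$ and is continuous, then it generates the evolution \cite[Theorem 4.1]{RS}. So $W$ generates $\gamma$.

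Next let $Z$ and $\tilde Z$ solve (\ref{backward}) for $W$ and $\tilde W$, both starting from $\mathrm{i}y$. By Gronwall's inequality,
$$
|Z_T-\tilde Z_T|\le2\|W-\tilde W\|_\infty\exp\int_0^T\frac{2\,ds}{|Z||\tilde Z|}\le2\|W-\tilde W\|_\infty\frac{(Y_T\tilde Y_T)^{1/2}}y\le\frac{6\|W-\tilde W\|_\infty}y .
$$
Optimizing over $y$ proves (\ref{continuity}) for any two functions that satisfy (\ref{holder}) with the same constants.

It remains to show that $\gamma$ is simple. We say that there is a {\it collision} if, for some $0<S\le t\le1$ and one choice of the sign, a continuous function $x$, positive on $(0,S]$, satisfies
\begin{equation}
x(s)+2\int_0^s\frac{dv}{x(v)}=\pm(W_t-W_{t-s}).
\label{collision}
\end{equation}
This means that the evolution started at time $t-S$ swallows, at time $t$, a real point other than $W_{t-S}$. That cannot happen when $W$ generates a simple curve. For $W\in\OO$ there is no collision either. Indeed, $(t,\rho,S)$ would be a $K$-escape for every $\rho\le S$, whereas (\ref{criterion}) gives $\log(S/\rho)\le\Lambda(1+\log(1/S))$.

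All our estimates hold for the evolution started at any time $s$. It is therefore generated by a curve $\gamma^s$, and $\gamma(t)=f_s(\gamma^s(t))$. As there are no collisions, $\gamma^s(t)\in\HH\cup\{W_s\}$. So $\gamma(t)\in H_s\cup\{\gamma(s)\}$ for $t>s$. Suppose that $\gamma(t_2)=\gamma(t_1)$ with $t_1<t_2$, or that $\gamma(t_2)$ is real with $t_1=0<t_2$. Then $\gamma(t_2)\notin H_s$ for all $s\in(t_1,t_2)$, so $\gamma$ is constant on this interval. This is impossible, since the domains $H_s$ strictly decrease. Theorem 1(a) is proved.

\section{Perturbations of the Driving Function}

We first prove Theorem 1(c). Multiply (\ref{escape}) by $s^{-3/2}$ and integrate over $[\rho,S]$. The right side gives at most $2K+\mu_W$. By the inequality of arithmetic and geometric means, the left side gives
$$
\int_\rho^S\left(\frac{x(v)}{v^{3/2}}+\frac{2\theta_K(v^{-1/2}-S^{-1/2})}{x(v)}\right)dv\ge2\sqrt{2\theta_K}\int_\rho^S\left(1-\sqrt{v/S}\right)^{1/2}\frac{dv}v\ge2\sqrt{2\theta_K}\,(\ell-2).
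$$
So every chain of $K$-escapes satisfies $2\sqrt{2\theta_K}\,\ell(\C)\le\mu_W(\C)+(2K+8)N$. Since $2\sqrt{2\theta_K}\to4$ as $K\to\infty$, the condition $[W]<4$ implies (\ref{criterion}).

We turn to Theorem 1(b). Let $W$ satisfy (\ref{criterion}), and put $\theta=\theta_K$ and $\theta'=\theta_{2K}>\theta$. The idea is that an escape of $W+h$ is made up, at most scales, of escapes of $W$. For a large $A$ put
$$
A'=2K+2A+1,\qquad D=A'^2,\qquad \delta=\frac{\theta'-\theta}{6A'} .
$$
In this section $C$ denotes absolute constants.

Let $(t,\rho,S)$ be a $2K$-escape of $W+h$, with function $x$ and, say, the sign $+$. Consider the scales $s_k=2^k\rho\le S$, $k\ge0$. Call $k$ good if
$$
2s_k\le S,\qquad \omega_W(t,s_k)\le A,\qquad \omega_h(t,s_k)\le\delta,
$$
and bad otherwise. The last index is always bad. Since $\int_{s_k}^{2s_k}\omega(t,s)\,ds/s\ge\omega(t,s_k)/3$, the block has at most $1+3\mu_W/A+3\mu_h/\delta$ bad indices.

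Take a maximal run of good indices, and let $a\le a'$ be its first and last scales. For $s\in[a,a']$ the escape inequality gives
$$
x(s)+\theta'\int_\rho^s\frac{dv}x\le A'\sqrt a+W_{t-a}-W_{t-s}+\delta\sqrt{2s}.
$$
In particular $x(s)\le2A'\sqrt s$ on $[a,a']$. For $s\in[2a,a']$ we then have
$$
(\theta'-\theta)\int_{s/2}^s\frac{dv}x\ge\frac{(\theta'-\theta)\sqrt s}{4A'}\ge\delta\sqrt{2s},
$$
and consequently
$$
x(s)+\theta\int_\rho^s\frac{dv}x\le\sqrt{Da}+W_{t-a}-W_{t-s}.
$$
Call the run long if $a'\ge(D+1)a$. In this case the last inequality shows that $(t-a,Da,a'-a)$ is a $K$-escape of $W$, with function $x(a+\cdot)$. Its length is at least $\log(a'/a)-\log(2D)$.

Now cut $[t-S,t]$ at the points $t-s_k$, leaving out the last index and the indices interior to long runs. Regard the pieces that come from long runs as the escapes just found, and all other pieces as trivial blocks. Do this in every block of a chain $\C$ of $2K$-escapes of $W+h$. The result is a chain $\C'$ of $K$-escapes of $W$.

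Let $b$ be the total number of bad indices in $\C$. There are at most $b$ runs, and a run that is not long has at most $C\log D$ indices. So $\C'$ has at most $b$ blocks from long runs and at most $Cb\log D$ trivial blocks.

Next we bound the ratios $\rho_{i+1}/S_i$ in $\C'$. Inside one block of $\C$ such a ratio is at most $2D$ when the next piece comes from a long run, and at most $6$ otherwise. At the end of a block of $\C$ it is at most $4$ times the corresponding ratio for $\C$. Therefore
$$
|\C'|\le|\C|+Cb\log D,\qquad \ell(\C')\ge\ell(\C)-Cb\log D .
$$
Applying (\ref{criterion}) to $\C'$, we obtain
$$
\ell(\C)\le\Lambda|\C|+C(\Lambda+1)\log D\left(N+\frac{3\mu_W(\C)}A+\frac{3\mu_h(\C)}\delta\right).
$$
Since $(\log D)/A\to0$, we can fix $A$ so that the term with $\mu_W$ is at most $\frac14(\ell(\C)+|\C|)$. Then we can fix $\varepsilon$ so that, for $[h]<\varepsilon$, the term with $\mu_h$ is at most $\frac14\ell(\C)$ plus a multiple of $|\C|$. Hence $W+h$ satisfies (\ref{criterion}) with $2K$ in place of $K$.

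If $\|h\|_\W<\varepsilon$, the new constant $\Lambda$ does not depend on $h$. So (\ref{continuity}) holds on this neighbourhood, and Theorem 1 is proved.

\section{Computation of the Threshold}

From now on $B$ is two-sided, and constants may depend on $\kappa$ and $c$.

We will use the following comparison. Let $F$ be continuous, and let a measurable $x\ge0$ satisfy $x(s)+\theta\int_0^sdv/x\le F(s)$. The map $x\mapsto F-\theta\int_0^\cdot dv/x$ preserves order, so its iterates increase and are bounded by $F$. By dominated convergence they tend to a continuous solution $\bar x\ge x$ of the corresponding equality.

\medskip\noindent
{\bf A single escape.} Let $\Pi(x_0,S)$ be the probability that the solution of
\begin{equation}
x(s)+2\int_0^s\frac{dv}{x(v)}=x_0+\sqrt\kappa B_s+c\sqrt s
\label{extremal}
\end{equation}
stays positive on $[0,S]$. By the comparison, $\Pi$ is nondecreasing in $x_0$ and $c$. It is also the probability that the inequality $\le$ in (\ref{extremal}) has a positive continuous solution. We claim that
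\begin{equation}
C^{-1}(x_0^2/S)^{\lambda}\le\Pi(x_0,S)\le C(x_0^2/S)^\lambda,\qquad S\ge x_0^2,\quad\lambda=\lambda(\kappa,c).
\label{survival}
\end{equation}

By scaling take $x_0=1$. The process $\xi_u=e^{-u/2}x(e^u)$, $u\ge0$, is a diffusion killed at $0$, and its generator is the operator in (\ref{eigen}). Its semigroup $P_u$ is self-adjoint in $L^2(\varpi)$; we write $(\cdot,\cdot)$ for the scalar product. Conjugation by $\sqrt\varpi$ turns minus the generator into
\begin{equation}
-\frac\kappa2\frac{d^2}{d\xi^2}+\frac1{8\kappa}\left(c-\frac4\xi-\xi\right)^2+\frac1{\xi^2}-\frac14 .
\label{schrodinger}
\end{equation}
This operator has discrete spectrum and a simple lowest eigenvalue with positive eigenfunction. Its form domain does not depend on $(\kappa,c)$. Hence $\lambda$ is real-analytic in $(\kappa,c)$ by analytic perturbation theory for forms \cite[Chapter VII, \S4]{K}.

For $c=0$ the process $x/\sqrt\kappa$ is a Bessel process of dimension $1-4/\kappa$. Started from a small $\xi$, it survives for a fixed time with probability at most $C\xi^{1+4/\kappa}$. The drift $c\sqrt s$ has finite energy on $[1,e]$. So Girsanov's theorem and H\"older's inequality give $P_11(\xi)\le C\xi^{\frac23(1+4/\kappa)}$ for small $\xi$, and therefore $P_11\in L^2(\varpi)$.

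Further, $x(1)\le1+c+\sqrt\kappa|B_1|$, and the density $p$ of the right side satisfies $p/\varpi\in L^2(\varpi)$. By monotonicity in the starting point,
$$
\Pi(1,e^{u+1})\le(p/\varpi,P_uP_11)\le Ce^{-\lambda u}.
$$
For the lower bound, the solution survives to time $1$ with $x(1)\ge1$ with positive probability. If $\chi$ is the indicator of $[\frac12,1]$, then $P_u1(1)\ge C^{-1}(\chi,P_u\chi)\ge C^{-1}e^{-\lambda u}$ by monotonicity and the spectral theorem. This proves (\ref{survival}).

For $c=0$ the ground state is $\Psi=\xi^{1+4/\kappa}$, and
\begin{equation}
\lambda(\kappa,0)=\frac12+\frac2\kappa .
\label{lambda0}
\end{equation}
By (\ref{survival}), $\lambda$ is nonincreasing in $c$. A trial function equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$ shows that $\lambda\to0$ as $c\to\infty$. Being analytic, $\lambda$ is strictly decreasing in $c$. Thus (\ref{threshold}) makes sense, with $\lambda>1$ for $c<c_*$ and $\lambda<1$ for $c>c_*$.

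\medskip\noindent
{\bf Counting chains.} For each block of a chain define integers $p_j,q_j\ge0$ by
$$
2^{-p_j}\le\rho_j<2^{1-p_j},\qquad 2^{q_j}\le S_j/\rho_j<2^{q_j+1}.
$$
Let $\tau_j$ be the largest multiple of $2^{-p_j}$ not exceeding $t_j-\rho_j$. We call the sequence $(p_j,q_j,\tau_j)_{j\le N}$ the {\it type} of the chain. Within one type, $\ell(\C)$ and $|\C|$ vary by $O(N)$. We evaluate them on a fixed representative.

We claim that for every $\eta>0$ there is $C_\eta$ such that
\begin{equation}
\sum_{\rm types}\exp\big(-(1+\eta)\ell(\C)-C_\eta|\C|\big)\le1 .
\label{count}
\end{equation}
Put $g_j=\lfloor\log_+(\rho_{j+1}/S_j)\rfloor$ and $d_j=\lfloor\log_+(S_j/\rho_{j+1})\rfloor$. By (\ref{telescope}), $\sum d_j\le\ell(\C)+|\C|$. So the summand in (\ref{count}) is at most
$$
\prod_j2^{-(1+\eta/2)q_j}\,e^{-\eta d_j/2}\,e^{-(C_\eta-\eta)(1+g_j)} .
$$
Build the type from $j=N$ down to $j=1$. Given the data of block $j+1$ and the numbers $q_j,g_j,d_j$, there are $O(1)$ possible values of $p_j$. Also $t_j=t_{j+1}+S_j$ is known up to $O(S_j+\rho_{j+1})$; for $j=N$ this holds because $\rho_{N+1}=1$. So there are $O(2^{q_j}e^{g_j})$ possible values of $\tau_j$. For large $C_\eta$ the sum over the data of one block is therefore at most $1/2$. Summing over $N$ gives (\ref{count}).

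The factor $2^{q_j}$ in this count is the reason why $\lambda$ must be compared with $1$.

\medskip\noindent
{\bf Brownian paths belong to $\W$.} For a given type consider the intervals
$$
J_{jk}=[\tau_j-2^{k+1-p_j},\ \tau_j+3\cdot2^{-p_j}],\qquad 0\le k\le q_j+1,
$$
and put $\Omega=\sum_{j,k}|J_{jk}|^{-1/2}\osc_{J_{jk}}B$. The interval $J_{jk}$ contains $[t_j-2^k\rho_j,t_j]$ and has comparable length. Hence $\mu_B(\C)\le C\Omega$ for every chain of this type. The sum has $n\le C(\ell(\C)+|\C|)$ terms, and $\langle\Omega\rangle\le Cn$.

Let $G=\sum_{j,k}|J_{jk}|^{-1/2}\mathbf 1_{J_{jk}}$. Then $\Omega$ is Lipschitz in the Cameron--Martin norm with constant $\|G\|_2$. Each block contributes $O(1)$ intervals of each dyadic size. Each interval $J_{jk}$ lies within distance $C|J_{jk}|$ of a part of its own block of comparable length, and the blocks do not overlap. So a given interval meets only boundedly many $J_{jk}$ of any one dyadic size at least its own. It follows that
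$$
\|G\|_2^2\le2\sum_J\ \sum_{|J'|\ge|J|,\ J'\cap J\ne\emptyset}\big(|J|/|J'|\big)^{1/2}\le Cn .
$$
The Gaussian concentration inequality \cite{Bo} gives $\Prob(\Omega>\langle\Omega\rangle+v)\le\exp(-v^2/2\|G\|_2^2)$. If $v$ is a large multiple of $\ell(\C)+|\C|$, these probabilities are summable over types by (\ref{count}). By the Borel--Cantelli lemma there is an almost surely finite $C_B$ with
\begin{equation}
\Omega\le C_B(\ell(\C)+|\C|)\quad\mbox{for all types.}
\label{gauss}
\end{equation}
In particular $B\in\W$.

\medskip\noindent
{\bf Below the threshold.} Let $c<c_*(\kappa)$. By continuity of $\lambda$, we can fix $K$ so large that, with $\theta=\theta_K$,
$$
\lambda':=\lambda\big(2\kappa/\theta,\ c\sqrt{2/\theta}\big)=1+2\eta,\qquad\eta>0 .
$$
Let $W=\sqrt\kappa B+h$ with $\|h\|_{1/2}\le c$, and let $\C$ be a chain of $K$-escapes of $W$.

Take a block with $q_j\ge2$, and put $S_j'=2^{q_j-p_j-1}$. Since $t_j-2\rho_j<\tau_j\le t_j-\rho_j$, the interval $[\tau_j-S_j',\tau_j]$ lies inside the block. Restrict (\ref{escape}) to this interval and use $|h_{\tau_j}-h_{\tau_j-s}|\le c\sqrt s$. We find a continuous $x>0$ on $[0,S'_j]$ with
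\begin{equation}
x(s)+\theta\int_0^s\frac{dv}x\le m_j2^{-p_j/2}\pm\sqrt\kappa\,(B_{\tau_j}-B_{\tau_j-s})+c\sqrt s .
\label{dominated}
\end{equation}
Here $m_j=\lceil C(1+|J_{j0}|^{-1/2}\osc_{J_{j0}}B)\rceil$, which we define for all $j$. The function $h$ no longer appears.

Now fix a type and a deterministic vector of positive integers $m_j$. Let $E_j$ be the event that (\ref{dominated}) has a positive continuous solution for one of the signs. If $q_j\le1$, let $E_j$ be the sure event. Dividing (\ref{dominated}) by $\sqrt{\theta/2}$ and applying (\ref{survival}), we get
$$
\Prob(E_j)\le Cm_j^{2\lambda'}2^{-\lambda'q_j}.
$$
The events $E_j$ are independent, because they depend on increments of $B$ over non-overlapping intervals. By (\ref{count}), for a large $C$,
$$
\Big\langle\sum_{\rm types}\ \sum_{m_1,\dots,m_N}\mathbf 1_{E_1\cap\dots\cap E_N}\ e^{\eta\ell(\C)-C|\C|}\prod_jm_j^{-2\lambda'-2}\Big\rangle<\infty .
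$$
So the sum is almost surely finite, and it bounds each of its terms. Hence there is a finite random $C_B'$ such that, for all $h$ and all chains of $K$-escapes of $\sqrt\kappa B+h$,
$$
\eta\,\ell(\C)\le C'_B|\C|+(2\lambda'+2)\sum_j\log m_j .
$$
Finally, $\sum m_j\le C(N+\Omega)$ and $\log m\le\varepsilon m+C_\varepsilon$. Use (\ref{gauss}), and take $\varepsilon$ small in terms of $C_B$. The last term is then at most $\frac\eta2\ell(\C)$ plus a random multiple of $|\C|$.

This is (\ref{criterion}), with $\Lambda$ independent of $h$. Also $\|W\|_\W\le\sqrt\kappa\|B\|_\W+2c$. Theorem 2(a) now follows from Section 2.

\medskip\noindent
{\bf Above the threshold.} Let $c>c_*(\kappa)$, so that $\lambda<1$. We work first on the time interval $[0,2]$. For $T\in[1,2]$ and $0<\varepsilon<1$, let $E_\varepsilon(T)$ be the event that the solution of (\ref{extremal}) stays positive on $[0,1]$, with $x_0=\varepsilon$ and with $B_T-B_{T-s}$ in place of $B_s$. Its probability is $\Pi_\varepsilon=\Pi(\varepsilon,1)$.

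Let $T'<T$. The event $E_\varepsilon(T)$ requires survival up to time $T-T'$. This depends only on the increments of $B$ in $[T',T]$, so it is independent of $E_\varepsilon(T')$. By (\ref{survival}),
$$
\Prob\big(E_\varepsilon(T)\cap E_\varepsilon(T')\big)\le C\Big(\frac{\varepsilon^2}{T-T'}\Big)^\lambda\Pi_\varepsilon\le\frac{C\,\Pi_\varepsilon^2}{(T-T')^\lambda}.
$$
Since $\lambda<1$, the Lebesgue measure of $\{T:E_\varepsilon(T)\mbox{ holds}\}$ has mean $\Pi_\varepsilon$ and second moment at most $C\Pi_\varepsilon^2$. So it is positive with probability at least $1/C$, uniformly in $\varepsilon$. Consequently, with probability at least $1/C$ there are sequences $\varepsilon_n\to0$ and $T_n\to T$ for which $E_{\varepsilon_n}(T_n)$ holds.

Let $x_n$ be the corresponding solutions and $x=\limsup x_n$. By Fatou's lemma,
$$
x(s)+2\int_0^s\frac{dv}x\le F(s):=\sqrt\kappa\,(B_T-B_{T-s})+c\sqrt s,\qquad 0\le s\le1 .
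$$
The comparison gives a continuous solution $\bar x\ge0$ of the equality. It vanishes at $0$ and is positive almost everywhere.

Take $h_t=c\sqrt T-c\sqrt{(T-t)_+}$ and $W=\sqrt\kappa B+h$. Then $\|h\|_{1/2}=c$ and $W_T-W_{T-s}=F(s)$. Any excursion of $\bar x$ away from zero gives a collision (\ref{collision}). So $W$ does not generate a simple curve.

The construction is invariant under Brownian scaling and time translation. Carry it out in infinitely many disjoint subintervals of $[0,1]$, using the same formula for $h$. The trials are independent and have the same positive probability of success, so almost surely one succeeds. This proves Theorem 2(b).

For $\kappa\ge4$ it applies to every $c>0$. By Theorem 1(a,b), $\sqrt\kappa B$ then cannot belong to $\OO$. Theorem 2 is proved.

\medskip\noindent
{\bf The ends of the transition curve.} Put $c=4-b\sqrt\kappa$ with fixed $b>0$, and let $\kappa\to0$. Since $\xi+4/\xi-4=(\xi-2)^2/\xi$, the potential in (\ref{schrodinger}) is at least
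$$
\frac{b^2}8+\frac{(\xi-2)^4}{8\kappa\xi^2}+\frac1{\xi^2}-\frac14\ge\frac{b^2}8-o(1).
$$
A trial function of width $\kappa^{3/8}$ centred at $\xi=2$ gives the matching upper bound. So $\lambda\to b^2/8$, which is the first formula in (\ref{ends}).

At $(\kappa,c)=(4,0)$ the square of the ground state of (\ref{schrodinger}) is proportional to $\xi^3e^{-\xi^2/8}$. First order perturbation theory gives
$$
\frac{\partial\lambda}{\partial c}=-\frac1{16}\,\frac{\int_0^\infty(4\xi^2+\xi^4)e^{-\xi^2/8}d\xi}{\int_0^\infty\xi^3e^{-\xi^2/8}d\xi}=-\frac{\sqrt{2\pi}}8,
$$
while $\partial\lambda/\partial\kappa=-1/8$ by (\ref{lambda0}). This gives the second formula.

\section{Concluding Remarks}

For $\kappa<4$, the existence of the SLE curve, its simplicity, and the H\"older continuity of the curve and of the conformal maps all follow from one property of the driving path. This property is open in $\W$ and is shared by the driving functions of Lind's theorem. Probability is needed only to check it, and the distance from $\sqrt\kappa B$ to its failure in the H\"older-$1/2$ norm is $c_*(\kappa)$.

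Several questions remain. We have not decided what happens on the transition curve $c=c_*(\kappa)$. Above it we have shown that the curve can fail to be simple, but not that it can fail to exist. We also do not know whether $\OO$ is the whole interior, in $\W$, of the set of driving functions that generate simple curves and satisfy (\ref{holder}).

For the integral means spectrum, (\ref{holder}) gives the bound $\beta(q)\le(1-\alpha)q$, $q>0$, for every $W\in\OO$. It would be interesting to know whether the exact SLE spectrum persists under all perturbations with $[h]=0$, and to carry the present theory over to the whole-plane evolution of \cite{LY}.

\end{document}
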